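# Undirected Single-Source Shortest Paths in Deterministic $m\cdot 2^{O(\log^* n)}$ Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic comparison-addition algorithm for single-source shortest paths in undirected graphs with nonnegative real lengths. For every fixed $\beta$ it runs in $O(m+n\log^{(\beta)}n)$ time, where $\log^{(\beta)}$ is the $\beta$-fold logarithm. Letting $\beta$ grow gives $(m+n)2^{O(\log^* n)}$ time. The best previous bound was $O(m+n\log\log\log n)$, in expectation.

## 1. Introduction

We consider single-source shortest paths (SSSP) in an undirected graph with $n$ vertices, $m$ edges and nonnegative real lengths. Lengths may only be added and compared. Indices and pointers are handled on an ordinary RAM. The previous bounds are as follows.

| Source | Time | Type |
|---|---|---|
| Dijkstra; Fredman and Tarjan [FT] | $O(m+n\log n)$ | deterministic |
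| Pettie and Ramachandran [PR] | $O(m\alpha(m,n)+\min\{n\log n,n\log\log r\})$, for length ratio $r$ | deterministic |
| Duan, Mao, Shu and Yin [D23] | $O(m\sqrt{\log n\log\log n})$ | randomized; deterministic in [Y, D26] |
| Kadria and Roditty [KR] | $O(m\sqrt{\log n}\,(\log\log n\cdot\log\log\log n)^{1/4})$ | randomized |
| Grishin and Zabokritskiy [GZ] | $O(n\sqrt{\log n}\,(\log\log n)^{1/4})$, for $m=O(n)$ | deterministic |
| Gholami and Hajiaghayi [GH] | $O(m+n\log\log\log n)$ | expected time |

Logarithms are binary and truncated below at 1.

**Theorem 1.** *There are an absolute constant $C$ and a deterministic comparison-addition algorithm that, given any integer $\beta\ge1$, solves undirected SSSP with nonnegative real lengths in worst-case time*
$$O\big(C^{\beta}(m+n\log^{(\beta)}n)\big).$$

The case $\beta=3$ matches [GH] without randomness, and $\beta=4$ improves on it. Taking $\beta=\log^*n$ gives $(m+n)2^{O(\log^*n)}$. The time is linear whenever $m\ge n\log^{(\beta)}n$ for some fixed $\beta$. We do not obtain linear time for $m=O(n)$.

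**Approach.** We choose a sparse set of *sites* and let the *height* $\pi(v)$ be, essentially, the distance from $v$ to the nearest site. A clock sweeps the values $d(v)+\pi(v)$, where $d$ is the distance from the source. The graph is covered by overlapping *regions*, in each of which the height varies by a constant factor. A ball of radius much less than the height of its center has only polylogarithmically many vertices. A short search inside a region is therefore a problem of the same kind with an exponentially smaller parameter. Each vertex takes part in $O(1)$ such searches, so each level of recursion costs a constant factor.

The difficulty is to schedule the regions without sorting their heights. If all sites next to a region are reached at almost the same time, two searches suffice, in a topological order. Otherwise the timer of one of those sites already runs at roughly the region's scale, and the region can join the clock there cheaply.

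**Credit.** Handling a vertex when its nearest sample is reached is due to [D23]. Computing the distances to the sample first, and then running bounded searches, follows [KR]. The key $d+\pi$ is that of A* search [HNR]. Minimum spanning trees and bucketing were used for SSSP in [T, PR], and heaps of iterated-logarithmic size come from [FT]. A distance-to-pivot coordinate, cut into overlapping windows on local grids, also appears in [GH]. What is new is the self-reduction in Proposition 2 and the scheduler that proves it.

## 2. The recursion

Contract zero-length edges, delete loops, and keep only the shortest of parallel edges. Fix
$$K=128,\qquad q=\max\{q_0,\lceil\log^{(\beta)}n\rceil\},$$
where $q_0$ is a sufficiently large constant.

**Arithmetic.** A difference is stored as a pair of sums. Multiplication by an integer $c$ takes $O(\log c)$ additions. We divide only by constant powers of two, nested $O(1)$ deep per level of recursion. Every number is therefore stored as $y/2^i$ with $i=O(\beta)$. This slows the algorithm by a factor $O(\beta)$, which $C^\beta$ absorbs.

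**Tools.** We use linear-time selection [B], constant-time lowest common ancestors after linear preprocessing [HT], and the following.

* Fibonacci heaps, with amortized constant-time insertion and decrease-key and logarithmic extraction [FT].
* Minimum spanning trees in $O(im')$ time for $n'$ vertices and $m'\ge n'\log^{(i)}n'$ edges [FT]. Sparser graphs are padded with parallel edges.
* Search trees with logarithmic search and constant-time updates at a known position [LO].

**Oracles.** An *instance* $(H,\delta)$ consists of a simple undirected graph with positive lengths $w$ and a number $\delta>0$. For $X\subseteq V(H)$ put
$$\|X\|=\sum_{v\in X}(\deg_Hv+q),\qquad \|H\|=\|V(H)\|.$$
A *query* gives labels $\ell(x)\in[0,\delta]$ to a nonempty set of sources. It defines $d(v)=\min_x(\ell(x)+\operatorname{dist}_H(x,v))$. The answer lists all pairs $(v,d(v))$ with $d(v)\le\delta$. A vertex is *near* if $d(v)\le8\delta$.

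An oracle has *overhead* $f$ if its preprocessing and any sequence of queries together take time at most $f\cdot(\|H\|+\sum_i\|X_i\|)$, where $X_i$ is the near set of the $i$th query.

**Locality.** An instance is *$k$-local* if every component formed by the edges shorter than $\delta/k$ has at most $k$ vertices. Let $(H,\delta)$ be $k$-local with $N$ vertices. Call it *large* if $N>k$. Otherwise call it *small* and reset $k:=N$. Put $p=1$ if $\log^2k\le q$. Otherwise let $p$ be the least power of two that is at least $\log^2k$.

An instance on a subgraph of $H$ is *admissible* if

1. $p>1$ and the instance is $4K^2p^2$-local, or
2. $H$ is large and the instance has at most $k$ vertices.

**Proposition 2.** *Suppose that $H$ is large or $p>1$. Given oracles of overhead $f$ for admissible instances, we can build an oracle of overhead $O(f+\beta)$ for $(H,\delta)$.*

*Proof of Theorem 1.* For a small instance with $p=1$, truncated Dijkstra has overhead $O(1)$, since $\log N\le q$. To every other instance apply Proposition 2 recursively.

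A step of type 2 produces a small instance, so no two such steps are consecutive. A step of type 1 occurs only if $\log^2k>q$, and replaces $k$ by at most $16K^2\log^4k$. Since $q_0$ is large, two steps of type 1 reduce $k$ to at most $\log k$. The depth is thus $O(\beta)$ and the overhead is $2^{O(\beta)}$.

Apply this to the input graph, with $k=n$ and $\delta$ the sum of all lengths. One query gives all distances in time $2^{O(\beta)}(m+qn)$. A shortest-path tree is then read off in linear time. ∎

The rest of the paper proves Proposition 2. Sections 3–5 describe the preprocessing and the data structures. Sections 6–8 treat queries.

## 3. Sites and heights

If $H$ is small, let $\varepsilon$ be the minimum of $\delta$ and all edge lengths. If $H$ is large, let $\varepsilon$ be the minimum of $\delta$ and all edge lengths that are at least $\delta/k$. Put
$$\eta=\delta/(4K^2),\qquad \varphi=\varepsilon/(4K^2).$$
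Compute a minimum spanning forest $T$ in $O(\beta\|H\|)$ time. Let $F$ consist of its edges of length at most $\eta/p$. Both thresholds $\delta/k$ and $\eta/p$ are applied without division, by binary search on medians. This takes linear time plus $O(\log N)$ multiplications by $k$ or $p$, hence $O(\|H\|)$ time.

Root each tree of $F$ and process it bottom-up. Whenever the remaining subtree of a vertex has at least $p$ vertices, make that vertex a *site* and remove the subtree, which we call its *cluster*. Let $S$ be the set of sites.

The components of $F-S$ have fewer than $p$ vertices. Clusters are disjoint, and each lies within distance $\eta$ of its site. Every cluster $X$ satisfies
$$\|X\|\ge pq\ge\log^2k. \tag{1}$$
Define
$$r(v)=\min\{\eta,\operatorname{dist}_T(v,S)\},\qquad h(v)=\min\{\eta,\operatorname{dist}_H(v,S)\}.$$
Two passes over $T$ compute $r$.

**Lemma 3.** *For $v\notin S$, the component of $v$ under the edges shorter than $r(v)/p$ has fewer than $p$ vertices. Moreover $r/p\le h\le r$.*

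*Proof.* The component is spanned by edges of $F$ shorter than $r(v)/p$. If it contained a site, the first site on a path of such edges from $v$ would be reached within $p$ edges. That contradicts the definition of $r(v)$. So the component lies within a component of $F-S$, and every path from $v$ to $S$ has an edge of length at least $r(v)/p$. ∎

**Local rounding.** Let $g$ be a positive function on the vertices and $c$ a constant. A *patch* is a component formed by the edges whose ends have $g$-values within a factor $c$ of each other. If $\mu$ is the minimum of $g$ on the patch of $v$, round $g(v)$ down to the form $\hat g(v)=\mu2^i$.

All values $\hat g(v)$ and their indices $i$ can be found in linear time. The grid of a patch has length linear in the size of the patch and is built by doubling. In a traversal from the minimum, the index changes by $O(1)$ across each edge.

**Lemma 4.** *The function $h$ can be computed in $O(f\|H\|)$ time.*

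*Proof.* If $p=1$, all vertices are sites. Assume $p>1$.

*Step 1: a 2-approximation.* Call an edge $uv$ *short* if $w(uv)\le\min\{r(u),r(v)\}$. Let $Q$ be a component formed by the short edges in $H-S$. For $v\in Q$ put
$$\ell(v)=\min\Big\{r(v),\ \min_{uv\in E(H)}(r(u)+w(uv))\Big\},\qquad \rho(v)=\min_{x\in Q}(\ell(x)+\operatorname{dist}_Q(x,v)).$$
Clearly $h\le\rho\le r$. We claim $\rho\le2h$, which is immediate if $h(v)=\eta$. Otherwise let $ux$ be the last non-short edge on a shortest path from $S$ to $v$. It exists because the first edge is not short. Since $w(ux)\le h(x)\le r(x)$, we have $r(u)<w(ux)$. Thus $\ell(x)\le2w(ux)$, and the claim follows.

Consider a short edge $uv$ with $r(u)\le r(v)$. Then $r(v)\le ph(v)\le2p\,r(u)$. Walk along $T$ from $v$ towards $u$ until the value of $r$ is at most $2r(u)$. The edges of this walk have length at most $w(uv)\le r(u)$. So each is short and changes $r$ by a factor of at most 2. Hence consecutive values of $r$ on $Q$, in sorted order, have ratio at most 2, and $\max_Qr\le2^{|Q|}\min_Qr$.

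We can therefore build the grid $a_i=\min\{p^i\min_Qr,\max_Qr\}$, $i\ge0$, with $O(|Q|)$ doublings. A traversal locates every value of $r$ in this grid in linear time. Put $a_{-1}=0$.

Start with the labels $\ell$. For $i=0,1,\dots$, up to the first $a_i=\max_Qr$, query the instance
$$\big(Q[\{v:a_{i-1}<r(v)\le a_{i+1}\}],\ a_i\big)$$
with its current labels that are at most $a_i$. Update the labels, and relax the edges of $Q$ at the returned vertices.

This instance contains every vertex with $a_{i-1}<\rho\le a_i$. By induction, round $i$ finds $\rho$ on those vertices. All vertices of the instance have $r\ge a_i/p$, so it is $p^2$-local by Lemma 3. Each vertex lies in at most two instances.

*Step 2: exact values.* Round $\rho$ on $H-S$ with $c=4$. For each patch and each value $a$ of $\hat\rho$ on it, form the instance induced by the vertices of the patch with $\hat\rho\in\{a,2a\}$, with distance bound $2a$. It is $2p$-local by Lemma 3. It is *responsible* for its vertices with $\hat\rho=a$.

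Require the instance responsible for $y$ to precede every instance with $a>\hat\rho(y)$ that contains a neighbor of $y$. These constraints are acyclic and linear in number. Give all vertices of $H-S$ the label $\eta$ and relax the edges at the sites. Then process the instances in topological order, querying and relaxing as before, now along all edges of $H$.

Let $\hat\rho(v)=a$ and $h(v)<\eta$. Every vertex of $H-S$ on a shortest path from $S$ to $v$ has $\rho\le2h(v)<4a$. So the maximal suffix on which $\rho\ge a$ lies in the instance responsible for $v$. The vertex before this suffix is a site or, by induction, has already been relaxed with its exact value. Hence $v$ receives $h(v)$. ∎

For each $v$ with $h(v)<\eta$, fix a nearest site, the *home* of $v$. Homes are found from $h$ in linear time. The *height* of $v$ is
$$\pi(v)=\max\{h(v),\varphi\}.$$
We have $\varphi\le\pi\le\eta$ and $|\pi(u)-\pi(v)|\le\operatorname{dist}(u,v)$.

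## 4. Regions

Round $\pi$ with $c=K^2$. For a vertex $v$ let $\sigma=\hat\pi(v)$. Consider the subgraph on the vertices of height in $[\sigma/K,K\sigma]$, with the edges of length at most $2K\sigma$. The component $A$ of $v$ in this subgraph, together with its *scale* $\sigma_A=\sigma$, is a *region*. We say that $A$ *owns* $v$. Thus $\sigma_A\le\pi(v)<2\sigma_A$.

A region lies within one patch. So every vertex has one owner and belongs to $O(1)$ regions, and all regions can be built in linear time.

**Lemma 5.** *The instance $(A,4K\sigma_A)$ is admissible.*

*Proof.* If $A$ contains a vertex of height $\varphi$, its edges have length at most $2K^2\varphi<\varepsilon$. Then $A$ is a single vertex if $H$ is small, and has at most $k$ vertices if $H$ is large. Otherwise $p>1$ and $r\ge h=\pi\ge\sigma_A/K$ on $A$. By Lemma 3 the instance is $4K^2p$-local. ∎

We build an oracle for each of these instances.

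**Boundaries.** A vertex $y$ is *above* $A$ if $\pi(y)>K\sigma_A$ and an edge of length at most $2\pi(y)$ joins $y$ to $A$. If $B$ owns such a vertex, we draw an *arc* $A\to B$. Then $\sigma_B>64\sigma_A$, so the arcs form an acyclic graph.

Let $L(A)$ be the set of vertices of height less than $\sigma_A/K$ that are joined to $A$ by an edge of length at most $2K\sigma_A$. The arcs out of $A$ and the set $L(A)$ have size $O(\|A\|)$.

**Classes.** Put $\kappa_1=N$, and put $\kappa_{j+1}=\lceil\log\kappa_j\rceil$ as long as $\log\kappa_j>q$. There are $O(\beta)$ such numbers, and $\sum_j1/\kappa_j\le1$. The *class* of $A$ is the last $j$ with $\kappa_j\ge|A|$, and we write $\kappa_A=\kappa_j$. Then
$$\log\kappa_A\le|A|+q=O(\|A\|). \tag{2}$$
We can therefore afford to compute
$$R(A)=24K\kappa_A^2\sigma_A.$$
Call $A$ *wide* if $R(A)\ge\eta$ and *narrow* otherwise. If $A$ is narrow, all vertices of $A\cup L(A)$ have homes. Let $Z(A)$ be the set of these homes. For a given query, let $\operatorname{far}(A)$ be the maximum of $d$ on $A\cup Z(A)$.

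**Lemma 6.** *The following hold for narrow regions.*

(a) *Every vertex of $A\cup Z(A)$ is within distance $(2K|A|+1)\sigma_A$ of every vertex of $A$.*

(b) *If $A\to B$, then $Z(A)\cap Z(B)\neq\emptyset$ and $\operatorname{far}(B)\le\operatorname{far}(A)+R(B)/(8\kappa_B)$.*

(c) *If $A\to B_1\to\dots\to B_s$ and every $R(B_i)<2R(A)$, then $\operatorname{far}(B_s)\le\operatorname{far}(A)+R(A)/2$.*

*Proof.* Part (a) follows from the definitions.

For (b), let $xy$ be an edge defining the arc, with $x\in A$. Then $w(xy)<4\sigma_B$ and $\pi(x)<2\sigma_B$. So $x\in B\cup L(B)$, and its home lies in both sets. By (a), $\operatorname{far}(B)\le d(x)+3K\kappa_B\sigma_B$, which gives the bound.

For (c), sum the increments from (b). Those of class $j$ grow geometrically along the path, so they total at most $2\cdot2R(A)/(8\kappa_j)$. Now sum over $j$. ∎

## 5. Timers

### 5.1 Gauges

A *gauge* will hold an upper bound on the time at which a site, or a group of close sites, is reached. Each gauge works over only $O(\log k)$ binary scales.

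Let $b(z,z')$ be the bottleneck distance, that is, the minimum over $z$–$z'$ paths of the longest edge. It is an ultrametric, and $\operatorname{dist}\le Nb$.

For narrow $A$, let $Z^*(A)$ be the union of $Z(A')$ over all $A'$ that reach $A$ by a directed path of narrow regions, including $A'=A$. Let $b(A)$ be the bottleneck diameter of $Z^*(A)$. By Lemma 6(b), it equals the largest bottleneck diameter of one of these sets $Z(A')$. Hence $b(A)\le2K\sigma_A$.

A narrow region $A$ is *tight* if $H$ is small and $8N\,b(A)\le\sigma_A$. All other narrow regions are *loose*. For narrow $B$ define the following regions, when they exist.

* $M_0(B)$ is a wide region of largest scale among those with a directed path to $B$.
* For $j\ge1$, $M_j(B)$ is a loose region of class $j$ and largest scale among those, other than $B$, that reach $B$ by a path of narrow regions.

A pair $(z,M)$ is *relevant* if $z\in Z(B)$ for some narrow $B$ satisfying one of the following:

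* $M=M_0(B)$;
* $M=B$ and $B$ is loose;
* $M=M_j(B)$ for some $j\ge1$, and $R(B)<2R(M)$.

Each relevant pair is assigned a gauge $g(z,M)$. Each gauge has a real interval as its *range*.

**Site gauges.** If $H$ is large or $M$ is wide, then $g(z,M)$ is the *site gauge* of $z$. Every site has one. Their common range is $[\sigma_*/K,4\delta]$. Here $\sigma_*=\varphi$ if $H$ is large. If $H$ is small, $\sigma_*$ is the minimum of $\eta$ and the scales of the wide regions.

**Set gauges.** Otherwise $g(z,M)$ is the *set gauge* of
$$X=\{z'\in S:16KN\,b(z,z')\le b(M)\}.$$
Equal sets share a gauge. Its range is the smallest interval containing $[\sigma_M/K,2R(M)]$ for all pairs $(z,M)$ assigned to it.

**Lemma 7.** *The sites of $g(z,M)$ are within distance $\sigma_M/8$ of one another. The sets $X$ form a laminar family. The endpoints of every range have ratio $k^{O(1)}$. All these objects can be computed in $O(\beta\|H\|)$ time.*

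*Proof.* The first claim follows from $\operatorname{dist}\le Nb$ and $b(M)\le2K\sigma_M$. The second holds for balls in any ultrametric.

For site gauges, $\varphi\ge\delta/(4K^2k)$ if $H$ is large. If $H$ is small, then $k=N$ and wide regions have scale at least $\eta/(24KN^2)$.

For a set gauge, let $\iota$ be the least bottleneck distance from $X$ to another site. Take a pair $(z,M)$ assigned to it, with its region $B$. Since $M$ is loose,
$$\iota>b(M)/(16KN)>\sigma_M/(128KN^2).$$
The set $Z^*(B)$ contains $z$ and has diameter $b(B)\ge b(M)>0$. It therefore contains a site at bottleneck distance $b(B)$ from $z$, and that site lies outside $X$. So $\iota\le2K\sigma_B\le4KN^2\sigma_M$. Thus $\sigma_M$ and $R(M)$ are within a factor $N^{O(1)}$ of $\iota$, which depends only on $X$.

The regions $M_j(B)$ are found by one pass over the arcs for each $j$. Bottleneck distances are needed only when $H$ is small. Reduce $T$ to the subforest spanning $S$, and replace each unbranched path without interior sites by its longest edge. Sort the remaining $O(|S|)$ edges and build their Kruskal merge tree. Lowest common ancestors give $b(z,z')$, and a pass over the arcs gives all $b(A)$.

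These numbers take only $O(|S|)$ values, so by (1) we can compute their multiples by $8N$ and $16KN$. Bucket the relevant pairs by the rank of $b(M)$. One sweep through the merges, relabeling the smaller side each time, then identifies all sets $X$. ∎

### 5.2 Levels and the clock

For each distinct range $[a,a']$, list the numbers $a,2a,4a,\dots$ up to $a'$. Sort the union. Scanning upwards, keep the first number and every number that is at least twice the last one kept. The kept numbers are the *levels*, stored in an array. By (1) this takes $O(\|H\|)$ time.

Write $\langle x\rangle$ for the largest level that is at most $x$. If $x$ lies in a range, then $\langle x\rangle>x/4$. The *levels of* $[a,a']$ are those from $\langle a\rangle$ to $\langle a'\rangle$. Consecutive ones have ratio between 2 and 4.

For a wide or loose region $A$ put
$$\lambda(A)=\langle\sigma_A/2\rangle\in(\sigma_A/8,\ \sigma_A/2].$$
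For wide $A$ we locate this level during preprocessing, by walking $O(\log\kappa_A)$ steps from the top of the array. **For narrow regions we do not locate it in advance**, since that would be too expensive.

During a query, a variable *now* increases from 0. An object may *subscribe* to a level, and is then *polled* periodically until it unsubscribes.

**Lemma 8.** *The clock can be run so that a subscriber of level $\lambda$ is first polled within time $\lambda$, and thereafter at intervals between $\lambda/2$ and $\lambda$. A poll or unsubscription costs $O(1)$. A subscription costs $O(\log k)$. It costs only $O(1+i)$ if it is made $i$ levels away from the top level or from a known occupied level.*

*Proof.* Keep the occupied levels in a sorted linked list, with a search tree [LO] over it. Each has a deadline, and deadlines are nondecreasing along the list. A newly occupied level $\lambda$ gets the smaller of $\mathit{now}+\lambda$ and the deadline of its successor.

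When *now* reaches the first deadline, take the shortest nonempty prefix $\lambda_1<\dots<\lambda_s$ such that the next deadline, if there is one, exceeds $\mathit{now}+\lambda_s$. Reset each deadline in the prefix to $\mathit{now}+\lambda_i$, and poll the subscribers of these levels. The deadlines stay sorted. The first level is polled at its deadline, and any other $\lambda_i$ at most $\lambda_{i-1}\le\lambda_i/2$ before its deadline. ∎

### 5.3 Countdowns

A *countdown* has an interval $[a,a']$ contained in a range, and a value $U$ that can only decrease. At creation $U\le\mathit{now}+a'$, and it subscribes to $\langle a'\rangle$.

At creation, at every poll, and whenever $U$ decreases, it does the following. While its current level $\lambda$ satisfies $U\le\mathit{now}+9\lambda$, it *rings* $\lambda$ and moves one level down. After ringing $\langle a\rangle$ it unsubscribes. Lemma 8 gives three properties.

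* **(C1)** If $\lambda$ has rung, then $U\le\mathit{now}+9\lambda$.
* **(C2)** If its level $\lambda$ has not rung, then $U>\mathit{now}+8\lambda$, also between polls.
* **(C3)** Its current level $\lambda$ satisfies $8\lambda<U-\mathit{now}\le36\lambda$.

By (C3) it is polled $O(1)$ times per level. Apart from its first subscription, it costs $O(\log(a'/a))$ in total, plus $O(1)$ per decrease.

Each gauge is a countdown over its range. *Giving* it a value replaces $U$ by the minimum of $U$ and that value. It is created when it first receives a value in a query. In every use below, that first value is at most *now* plus the top of the range.

## 6. Answering a query

We keep labels $D(v)\ge d(v)$. Initially they are the query labels at the sources and $\infty$ elsewhere. Proposed labels above $3\delta$ are ignored. Define
$$\operatorname{key}(v)=d(v)+\pi(v).$$
Keys are nondecreasing along shortest paths. A vertex $v$ is *done* if $D(v)=d(v)$ and its edges have been relaxed with this value. Keys and being done are used only in the analysis. The algorithm itself *declares* certain vertices, and we will show that these are done.

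All searching is carried out by one operation.

> **Call$(A)$.** Take as sources all $x\in A$ with $|D(x)-\mathit{now}|\le2K\sigma_A$. Query the oracle of $A$ with their labels, measured from $\mathit{now}-2K\sigma_A$. Update the label of every returned vertex and relax its edges in $H$. Declare every source $u$ owned by $A$ with $D(u)+\pi(u)<\mathit{now}$.

A region is *unstarted* or *started*. A started region is *active* or *passive*. Initially the wide regions are started and active, and the narrow regions are unstarted.

### 6.1 Unstarted regions

An unstarted region $B$ may carry *marks* $j\ge1$, and initially has none. Its *guard* is a region of largest scale among $M_0(B)$ and the regions $M_j(B)$ for its marks $j$. Put $\tau(B)=8\lambda(M)$ if the guard is $M$, and $\tau(B)=0$ if there is no guard. In the first case
$$\sigma_M<\tau(B)\le4\sigma_M<\sigma_B/16. \tag{3}$$

Whenever $x\in B$ receives a new label, including an initial one, we *post an alarm*. Let $z$ be the home of $x$, and let $U=D(x)+\pi(x)$.

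* If $B$ has guard $M$, give $U$ to $g(z,M)$ and list $B$ at level $\lambda(M)$ of this gauge.
* If $B$ has no guard and $H$ is large, do the same with the lowest level of the site gauge of $z$.
* If $B$ has no guard and $H$ is small, offer $U$ as the value of $z$ in a Fibonacci heap of sites, and list $B$ at $z$. A site is extracted, permanently, when *now* reaches its value.

The region becomes *ready* when that level rings or that site is extracted. If this has already happened, it becomes ready at once. By (C2), between events,
$$B\text{ unstarted and not ready}\ \Longrightarrow\ D(x)+\pi(x)>\mathit{now}+\tau(B)\ \text{ for all }x\in B. \tag{4}$$

### 6.2 Active regions

An active region $A$, of scale $\sigma$, is called periodically. The following structure supplies the sources without scanning $A$.

**Blocks.** During preprocessing, take an Euler tour of a spanning tree of $A$, and store each vertex at its first position. Cut the tour into *top blocks* as follows. If $A$ is narrow, the whole tour is one block. If $A$ is wide, blocks have between $c_0$ and $2c_0$ positions, where $c_0$ is the smaller of the tour length and the largest power of two that is at most $\eta/\sigma$.

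A block of $c$ positions with $\log c>q$ is cut recursively into child blocks of between $\lceil\log c\rceil$ and $2\lceil\log c\rceil$ positions. The children of any other block are its stored vertices. The depth is $O(\beta)$. Each block maintains the least label stored in it.

**Opening.** Each top block has a countdown, which is given the least label of the block minus $2K\sigma$.

* For wide $A$, it has interval $[\sigma/2,4\delta]$ and is created when the block first gets a label.
* For narrow $A$, it has interval $[\sigma/2,R(A)]$. It is created when $A$ becomes active, with initial value $\mathit{now}+R(A)$.

When the lowest level $\lambda(A)$ rings, the top block *opens*. While any top block is open, $A$ subscribes to $\lambda(A)$. The region is called on subscribing and at every poll.

**Sources.** An open block keeps its children in a Fibonacci heap, ordered by least label. Before a call, repeatedly extract from the open blocks all children with label at most $\mathit{now}+2K\sigma$. Extracted blocks open, and extracted vertices join a list. Remove from this list the vertices with label below $\mathit{now}-2K\sigma$. The remaining vertices are the sources.

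**Closing.** A block of $c$ positions closes permanently after a fixed number $\Theta(c)$ of polls, chosen so that at least $2K\sigma(c+2)$ time has passed since it opened.

### 6.3 Starting a region

> **Start$(A)$.**
> 1. If $A$ is loose, give $\mathit{now}+R(A)$ to $g(z,A)$ for all $z\in Z(A)$. If one of these gauges still has $U>\mathit{now}+\sigma_A/8$, make $A$ active. If none does, or if $A$ is tight, make $A$ passive.
> 2. For each arc $A\to B$: if $A$ is active, run Visit$(B,A)$; if $A$ is passive and $B$ is unstarted, run Start$(B)$.
> 3. Run Call$(A)$, finding the sources by scanning $A$. From this point $A$ counts as started.

Suppose that a gauge makes $A$ active. Its lowest level is at most $\sigma_A/K$, so by (C1) it is still subscribed. We also have $\sigma_A/8<U-\mathit{now}\le R(A)$. By (C3), its current level is within $O(\log\kappa_A)$ levels of both $\lambda(A)$ and $\langle R(A)\rangle$. From there we locate $\lambda(A)$ and create the countdown of $A$. By (2) this takes $O(\|A\|)$ time.

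> **Visit$(B,A)$.** Let $j$ be the class of $A$.
> 1. If $B$ is started or has mark $j$, return.
> 2. If $R(B)\ge2R(A)$, run Start$(B)$ and return.
> 3. Run Visit$(B',A)$ for every arc $B\to B'$.
> 4. Let $M$ be the guard that $B$ would have with mark $j$ added. If some $x\in B$ has $D(x)+\pi(x)<\mathit{now}+8\lambda(M)$, run Start$(B)$ and return.
> 5. Give $B$ mark $j$. If its guard changes, give $\mathit{now}+2R(A)$ to $g(z,M)$ for all $z\in Z(B)$, and then post an alarm for every labeled vertex of $B$.

Steps 4 and 5 need the level of $M'=M_j(B)$. The region $A$ is itself a candidate for $M_j(B)$, so
$$\sigma_A\le\sigma_{M'}<\sigma_B<2\kappa_j^2\sigma_A,\qquad R(B)<2R(A)\le2R(M').$$
The pairs used in step 5 are therefore relevant. Also, $\lambda(M')$ can be located from $\lambda(A)$ in $O(\log\kappa_j)=O(\|M'\|)$ steps. We do this at most once per region and keep the result for all later queries.

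A passive region $A$ *waits* until all vertices of $L(A)$ are declared, which a counter detects. It then *finishes*: we run Call$(A)$ again, by scanning, and declare all vertices that $A$ owns.

### 6.4 The main loop

There are three kinds of tasks:

* starting a ready region that is still unstarted;
* finishing a passive region;
* making a scheduled call of an active region.

Tasks are queued and executed one at a time, in any order. They never interrupt one another.

When no task remains, the algorithm is *idle*, and *now* advances to the next clock deadline or site-heap value. We regard *now* as passing through all intermediate times while idle. When it reaches $2\delta$, we output the vertices with $D\le\delta$ and undo the changes made by the query.

## 7. Correctness

We first show that no region is started much too early.

**Lemma 9.**

(a) *Every value given to a gauge on behalf of $z$, or offered for $z$ in the site heap, is at least $d(z)$.*

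(b) *When $B$ becomes ready, some vertex of $B$ has a home $z$ with $d(z)\le\mathit{now}+\sigma_B/8$.*

(c) *When Start$(B)$ is invoked, $\operatorname{far}(B)\le\mathit{now}+R(B)$. When Visit$(B,A)$ reaches step 3, $\operatorname{far}(B)\le\mathit{now}+\frac32R(A)$.*

(d) *When $A$ is made passive, $d(z)\le\mathit{now}+\sigma_A/4$ for all $z\in Z(A)$.*

*Proof.* We use induction over the execution.

(a) For alarms, the home of $x$ is within distance $\pi(x)$ of $x$. The other values are covered by (c).

(b) If the alarm used guard $M$, then (a), (C1) and Lemma 7 give
$$d(z)\le\mathit{now}+9\lambda(M)+\sigma_M/8\le\mathit{now}+5\sigma_M,$$
and $\sigma_M<\sigma_B/64$. Without a guard, $d(z)\le\mathit{now}+9\varphi/K$, and $\varphi\le\sigma_B$.

(c) The second statement follows from the first, applied to $A$, and Lemma 6(c). For the first statement there are three cases.

* If $B$ is ready, or is started in step 4 of Visit, then some $x\in B$ has $d(x)\le\mathit{now}+(K+1)\sigma_B$. Apply Lemma 6(a).
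* If $B$ is started by a passive $A$, then (d) gives $\operatorname{far}(A)\le\mathit{now}+(K+1)\sigma_A$. Apply Lemma 6(b).
* If $B$ is started in step 2 of Visit$(B,A)$, then Lemma 6(b) gives $\operatorname{far}(B)\le\mathit{now}+\frac32R(A)+\frac18R(B)\le\mathit{now}+R(B)$.

(d) For loose $A$, use (a) and Lemma 7. For tight $A$, let $A_0$ be the ready region whose task is running. Then $Z(A_0)\subseteq Z^*(A)$ and $\sigma_{A_0}\le\sigma_A$. By (b), some site of $Z^*(A)$ has $d\le\mathit{now}+\sigma_A/8$. All other sites of $Z^*(A)$ are within distance $N\,b(A)\le\sigma_A/8$ of it. ∎

Define $\operatorname{lead}(A)=\sigma_A/2$ if $A$ is started, and $\operatorname{lead}(A)=\tau(A)$ otherwise. By (3), leads never decrease. Every arc $A\to B$ has two properties.

* **(L1)** If $A$ is unstarted, then $\operatorname{lead}(B)\ge\tau(A)$.
* **(L2)** Whenever $A$ is called, $\operatorname{lead}(B)>\sigma_A$. If $A$ is passive, then $\operatorname{lead}(B)>5\sigma_A$.

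Both are clear if $B$ is started, since then $\operatorname{lead}(B)>32\sigma_A$. This is always the case when a passive $A$ is called. Suppose that $B$ is unstarted. For (L1), $B$ has every mark of $A$ by step 3 of Visit, and $M_j(B)$ has scale at least that of $M_j(A)$ for all $j\ge0$. For (L2), either $A$ is wide, or $A$ is loose and $B$ is marked with its class. In both cases the guard of $B$ has scale at least $\sigma_A$, and (3) applies.

Call a vertex *pending* if it is not done or its owner is unstarted. We will prove the following invariants.

* **(I1)** Every pending vertex $v$, with owner $A$, satisfies $\operatorname{key}(v)\ge\mathit{now}+\operatorname{lead}(A)$.
* **(I2)** If a waiting region $A$ was started at time $t_A$, then $\mathit{now}\le t_A+\sigma_A/2$.
* **(I3)** Declared vertices are done.

By (I1), every vertex with key less than *now* is done.

**Lemma 10.** *Assume (I1). Let $A$, of scale $\sigma$, own $v$, and let $\operatorname{key}(v)=\mathit{now}+\theta$ with $0\le\theta\le5\sigma$. Suppose that*

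(i) *$\theta\le\sigma$, or all vertices of $L(A)$ are done; and*

(ii) *every $y$ above $A$ with $\operatorname{key}(y)\le\operatorname{key}(v)$ and $d(y)<d(v)$ is done.*

*Then some $x\in A$ satisfies*
$$D(x)=d(x),\qquad \mathit{now}\le\operatorname{key}(x)\le\operatorname{key}(v),\qquad d(x)+\operatorname{dist}_A(x,v)=d(v).$$
*In particular $|D(x)-\mathit{now}|\le K\sigma$.*

*Proof.* On a shortest path from the sources to $v$, take the maximal suffix that uses only edges of $A$ and on which all keys are at least *now*. Let $x$ be its first vertex. If $x$ begins the path, its initial label is exact. Otherwise it suffices to show that its predecessor $y$ is done, because $d(x)\le3\delta$.

This is clear if $\operatorname{key}(y)<\mathit{now}$. Otherwise $\operatorname{key}(v)-\operatorname{key}(y)\le\theta$, and so
$$w(yx)\le\operatorname{dist}(y,v)\le\pi(y)-\pi(v)+\theta\le\pi(y)+\theta-\sigma. \tag{5}$$
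If $\pi(y)>K\sigma$, then $y$ is above $A$ by (5), and (ii) applies.

If $\pi(y)\le K\sigma$, then $w(yx)\le2K\sigma$. Maximality of the suffix forces $\pi(y)<\sigma/K$, so $y\in L(A)$. This cannot happen when $\theta\le\sigma$, for then (5) gives $\pi(y)\ge\operatorname{dist}(y,v)\ge\sigma-\pi(y)$. So $y$ is done by (i). ∎

**Lemma 11.** *Assume (I1) and (I3). After Call$(A)$, every vertex owned by $A$ with key at most $\mathit{now}+\sigma_A$ is done. After a finishing call, every vertex owned by $A$ is done.*

*Proof.* Vertices with key below *now* are already done. For the others, apply Lemma 10, whose condition (ii) follows from (L2) and (I1). In a finishing call, $L(A)$ is done by (I3), and Lemma 9(d) gives
$$\operatorname{key}(v)\le t_A+\sigma_A/4+2\pi(v)\le\mathit{now}+5\sigma_A$$
for every owned $v$. The vertex $x$ of Lemma 10 is a source of the call. So the call finds $d(v)$ and relaxes the edges of $v$. ∎

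**Lemma 12.** *Suppose that (I1) has held so far, and let $A$ be active, of scale $\sigma$. Section 6.2 supplies the correct sources. If at an idle moment some label in $A$ is within $2K\sigma$ of now, then $A$ has been called at a time at least $\mathit{now}-\sigma/2$.*

*Proof.* When a block of $c$ positions opens at time $s$, it stores a vertex with $d\le s+2K\sigma+9\lambda(A)$. For a top block this follows from (C1), together with Lemma 9(c) if $A$ is narrow. So all vertices of the block have $d<s+2K\sigma(c+1)$. When it closes, they have $d<\mathit{now}-2K\sigma$. Their keys are then below *now*, so their labels are exact.

An unopened top block has all its labels above $\mathit{now}+2K\sigma$, by (C2). Hence a vertex whose label is within $2K\sigma$ of *now* lies in an open top block and in no closed block. It is therefore extracted by the time of any call that needs it. Moreover $A$ is subscribed, and Lemma 8 gives the last claim. ∎

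**Lemma 13.** *The invariants (I1)–(I3) hold throughout the query.*

*Proof.* Initially $\operatorname{key}(v)\ge\pi(v)\ge\sigma_A\ge\operatorname{lead}(A)$ for the owner $A$ of $v$. Invariant (I3) is preserved by (I1) and Lemma 11. The other two can fail only when a lead increases or time advances.

*A region becomes started.* Lemma 11, applied to step 3 of Start, preserves (I1).

*Step 5 of Visit raises $\tau(B)$ to $\tau'$.* Suppose that $B$ owns a vertex $v$ with $\operatorname{key}(v)<\mathit{now}+\tau'$. Its key is at least *now* by (I1). After step 3, every $B'$ with $B\to B'$ has lead at least $\tau'$, as in (L1). So Lemma 10 applies, and gives $x\in B$ with $D(x)+\pi(x)<\mathit{now}+\tau'$. Step 4 would then have started $B$, a contradiction.

*Time advances.* Let $t'\le2\delta$ be the time to which the algorithm advances. Let $t^*$ be the last time at which (I1) and (I2) would hold in the current state. Suppose $t^*<t'$, and consider the idle moment $\mathit{now}=t^*$. One of the two invariants holds with equality.

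Suppose first that $\operatorname{key}(v)=t^*+\operatorname{lead}(A)$ for a pending $v$ with owner $A$. Choose such a $v$ with $d(v)$ least.

If $A$ is passive, it has not finished, since $v$ is not done. By (I2), $\operatorname{key}(v)\le t_A+\sigma_A$. So the first call of $A$ made $v$ done, a contradiction.

Otherwise apply Lemma 10. To check (ii), note that the owner of such a vertex $y$ has lead at least $\operatorname{lead}(A)$. This is (L1) if $A$ is unstarted, and follows from the proof of (L2) if $A$ is active. A pending $y$ would therefore contradict (I1) or the choice of $v$. We obtain a vertex $x$, and there are two cases.

* If $A$ is unstarted, then $D(x)+\pi(x)\le t^*+\tau(A)$. By (4), $A$ is ready, so the algorithm is not idle.
* If $A$ is active, Lemma 12 gives a call at a time $s\ge t^*-\sigma_A/2$. Since $\operatorname{key}(v)\le s+\sigma_A$, that call made $v$ done.

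Both cases are contradictions.

Suppose instead that $t^*=t_A+\sigma_A/2$ for a waiting $A$. Some $u\in L(A)$ is undeclared. Let $B$ be its owner. We have $\sigma_B\le\pi(u)<\sigma_A/K$, so Lemma 9(d) gives
$$\operatorname{key}(u)+\sigma_B\le t_A+\sigma_A/4+3\sigma_A/K<t^*.$$
By (I1), $B$ was started no later than time $\operatorname{key}(u)$, and $u$ has been done at all later times.

If $B$ is passive, it is still waiting, because $u$ is undeclared. This violates (I2) for $B$ at time $t^*$. If $B$ is active, apply Lemma 12 at the idle moment $\operatorname{key}(u)+\sigma_B$. It gives a call of $B$ at a time in $(\operatorname{key}(u),\operatorname{key}(u)+\sigma_B]$. The vertex $u$ was a source of that call and was declared in it. This is again a contradiction. ∎

At time $2\delta$, every vertex with $d(v)\le\delta$ has key at most $\delta+\eta<2\delta$, and is therefore done. Since $D\ge d$ everywhere, the answer is correct.

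## 8. Running time

Preprocessing takes $O((f+\beta)\|H\|)$ time. By (2), this also covers the one-time location of levels in Visit. Fix a query with near set $X$. Recall that each vertex lies in $O(1)$ regions.

**Calls.** A passive region is called at most twice. An active region of scale $\sigma$ is called $O(1)$ times in any time interval of length $\sigma$. Indeed, its polls are at least $\sigma/16$ apart, and each subscription lasts at least $\sigma$.

Consider a call at time $t$ of a region of scale $\sigma$. Every source $x$ has $|d(x)-t|\le2K\sigma$. The upper bound holds because $d\le D$. For the lower bound, either $\operatorname{key}(x)\ge t$, or $D(x)=d(x)$ by (I1).

A vertex $v$ that is near for the recursive query is within distance $32K\sigma$ of a source. Hence
$$|d(v)-t|\le34K\sigma.$$
So $v\in X$, and $v$ is near in only $O(1)$ recursive queries. The recursive queries therefore cost $O(f\|X\|)$ in total. They cause $O(\|X\|)$ relaxations. Each label change costs $O(\beta)$ for alarms and block minima.

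**Start, Visit and finishing.** By Lemma 9(c), a region that is started by Start or reaches step 3 of Visit lies within $X$. Such a region $A$ is started at most once, finishes at most once, and reaches step 3 at most once per class. Each of these costs $O(\|A\|)$, apart from recursive invocations, calls and gauges. Declaring a vertex $u$ updates $O(\deg u)$ counters, once. The total is $O(\beta\|X\|)$.

**Gauges and the site heap.** Every value they receive is at most $4\delta$. By Lemmas 7 and 9(a), all sites involved have $d\le5\delta$, so their clusters lie in $X$. By laminarity, the number of gauges used is at most a constant times the number of these sites. Each gauge or heap entry costs $O(\log k)$, plus $O(1)$ per value received and per listed region. By (1), the logarithmic costs total $O(\|X\|)$. The constant costs have been counted above.

**Blocks.** Suppose that the countdown of a top block is created. Then all vertices at its tour positions are near. For a narrow region this is Lemma 9(c). For a wide region, the block has a label at most $3\delta$ and diameter at most $4K\eta\le\delta$. A vertex $v$ occupies at most $\deg v+1$ positions of a tour, so these top blocks have $O(\|X\|)$ positions in total.

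The countdown of a narrow region costs $O(\log\kappa_A)=O(\|A\|)$. A countdown of a wide region costs $O(\log(\delta/\sigma_A))$. This is $O(c_0)$ unless the block is the whole tour, in which case it is $O(\log\kappa_A)=O(\|A\|)$.

An open block of $c$ positions is examined $O(c)$ times, which also pays for the polls of its region. Extracting a child block costs $O(\log c)$, which is linear in the size of that child. Extracting a vertex costs $O(q)$. Summing over the $O(\beta)$ layers of blocks gives $O(\beta\|X\|)$.

Undoing the changes at most doubles these costs. A query thus costs $O((f+\beta)\|X\|)$. This proves Proposition 2, and with it Theorem 1. ∎

## References

* [B] M. Blum, R. Floyd, V. Pratt, R. Rivest, R. Tarjan. Time bounds for selection. *JCSS*, 1973.
* [D23] R. Duan, J. Mao, X. Shu, L. Yin. A randomized algorithm for single-source shortest path on undirected real-weighted graphs. *FOCS*, 2023.
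* [D26] R. Duan, X. Mao, X. Shu, L. Yin. A faster directed single-source shortest path algorithm. *ICALP*, 2026.
* [FT] M. Fredman, R. Tarjan. Fibonacci heaps and their uses in improved network optimization algorithms. *JACM*, 1987.
* [GH] I. Gholami, M. Hajiaghayi. Linear single-source shortest path and minimum cut, almost. arXiv:2611.34911, 2026. Another version also lists D. Mittal as an author.
* [GZ] V. Grishin, A. L. Zabokritskiy. Improved bounds for directed SSSP in sparse and intermediate-density graphs. arXiv:2611.26453, 2026.
* [HNR] P. Hart, N. Nilsson, B. Raphael. A formal basis for the heuristic determination of minimum cost paths. *IEEE Trans. Systems Science and Cybernetics*, 1968.
* [HT] D. Harel, R. Tarjan. Fast algorithms for finding nearest common ancestors. *SIAM J. Comput.*, 1984.
* [KR] A. Kadria, L. Roditty. A faster undirected single-source shortest path algorithm. arXiv:2609.15247, 2026.
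* [LO] C. Levcopoulos, M. Overmars. A balanced search tree with O(1) worst-case update time. *Acta Informatica*, 1988.
* [PR] S. Pettie, V. Ramachandran. A shortest path algorithm for real-weighted undirected graphs. *SIAM J. Comput.*, 2005.
* [T] M. Thorup. Undirected single-source shortest paths with positive integer weights in linear time. *JACM*, 1999.
* [Y] S. Yan. Lossless derandomization for undirected single-source shortest paths and approximate distance oracles. arXiv:2510.12598, 2025.
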